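\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\begin{center}
{\Large\bf Shadows of Minimal Hypersurfaces:\\[2mm]
Hardt--Simon Regularity for Arbitrary Singular Cones}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\tableofcontents}

\section{Introduction}

The basic tool for moving an area minimizing hypersurface off a singular point is a theorem of Hardt and Simon \cite[Theorem 2.1]{HS}. If an area minimizing cone $C\subset\R^{n+1}$ is singular only at its tip, then each side of $C$ contains a smooth area minimizing radial graph, and every minimizing boundary in that side is a dilate of it. Blow-up arguments rely on the second assertion. It shows that \emph{every} minimizer approaching such a singular point from one side is smooth at the scale of its distance from that point.

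The proof rests on the asymptotics of Jacobi fields on $C$. From $\R^9$ on, the link of $C$ may itself be singular, and these asymptotics become much harder to control. Even in the weakly coercive case, Lohkamp's Martin theory \cite[Theorem 3]{L1} shows that positive solutions can have poles at all points of the singular set.

In this paper we prove the regularity assertion for \emph{every} area minimizing cone in every dimension. No strict stability, strict minimality or structure of the singular set is assumed. Moreover, the hypersurface beside the cone need only be a \emph{stationary integral varifold} whose density at infinity is less than twice that of the cone. Unless it is the cone, it turns out to be a smooth, area minimizing radial graph, invariant under all translations that preserve the cone.

\medskip\noindent\textbf{Shadows.}
Place a light source at the origin. The monotonicity formula expresses the density of a stationary varifold at infinity as an integral over all rays, to which every sheet met by a ray contributes. We show that the \emph{first} sheet alone contributes at least the perimeter of the shadow. For a varifold on one side of $C$, the shadow is bounded by the link of $C$. The first sheet then accounts for the whole density, so no sheet can be hidden behind it. The singular set of $C$ has measure zero and drops out of this count.

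\medskip\noindent\textbf{Earlier Work.}
For the Simons cone, the smooth minimizers on either side go back to Bombieri, De Giorgi and Giusti \cite{BDG}. Liu \cite{Li} extended \cite{HS} to one-sided minimizing cones with an isolated singularity. Wang \cite{W} proved that each side of an arbitrary minimizing cone contains \emph{some} smooth minimizing radial graph. For \emph{general} minimizers beside such a cone, Chodosh, Mantoulidis and Schulze \cite[Section 3]{CMS} proved a density drop, which replaces smoothness in their work on generic regularity. Simon \cite{S4} and Edelen and Sz\'ekelyhidi \cite{ES} proved Liouville theorems for cylinders $C_0\times\R^k$ where $C_0$ has an isolated singularity and is strictly stable and strictly minimizing. The result of \cite{ES} covers varifolds under the density bound used here.

The preprint \cite{L2} states smoothness and also uniqueness for minimizing boundaries beside any minimizing cone. Its proof invokes a criticality statement that does not hold in the stated generality, see Remark \ref{crit}. We use no result of \cite{L1} or \cite{L2}.

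\medskip\noindent\textbf{Remark.}
We do not prove that the radial graph is unique up to dilation for every cone. We reduce this question to cones without a Euclidean factor, and we settle it for all cylinders over minimizing cones with an isolated singularity.

\subsection{Basic Concepts and Notations}

Let $n\ge2$, and let $\omega_n$ be the volume of the unit ball in $\R^n$. Balls $B_R$ are centered at $0$.

\medskip\noindent\textbf{Varifolds.}
A \emph{stationary varifold} means a stationary integral $n$-varifold, in $\R^{n+1}$ unless stated otherwise. We write $\|V\|$ for its weight, $\spt V$ for the support of $\|V\|$, $\theta$ for its density and $\nu$ for a unit normal. Its density at infinity is
\[
\Theta(V):=\lim_{R\to\infty}\|V\|(B_R)/(\omega_nR^n).
\]
The multiplicity one varifold of a hypersurface $H$ is $|H|$, and $\Theta(H):=\Theta(|H|)$.

We freely use the monotonicity formula, the compactness theorems and Allard's regularity theorem, see \cite{S1}. In particular, $\|V\|(B_r(x))\ge\omega_nr^n$ for all $x\in\spt V$. This has three consequences.
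\begin{itemize}
\item If $\Theta(V)=0$, then $V=0$.
\item If stationary varifolds converge, their supports converge locally in Hausdorff distance.
\item If $|H|$ is stationary and $H\subset\spt V$, then $V-|H|$ is again a stationary varifold.
\end{itemize}

\noindent\textbf{Cones and Leaves.}
The argument does not require the cone to be minimizing.

\begin{definition}[Admissible Cones]
Let $E\subset\R^{n+1}$ be a connected open cone and $C=\partial E\neq\emptyset$. We call $(C,E)$ \textbf{admissible} if $|C|$ is a stationary varifold and there is a closed, dilation invariant set $\sigma\subset C$ with $\cH^{n-2}(\sigma)=0$ such that
\begin{itemize}
\item $C\setminus\sigma$ is a connected smooth hypersurface, dense in $C$;
\item near each point of $C\setminus\sigma$, the set $E$ is exactly one of the two sides of $C$.
\end{itemize}
We put $\Omega:=E\cap S^n$ and $\Gamma:=C\cap S^n$. A \textbf{leaf} in $E$ is a minimal hypersurface
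\[
H=\{e^{v(\xi)}\xi\mid\xi\in\Omega\},\qquad v\in C^\infty(\Omega),\quad v(\xi)\to\infty\ \text{ as }\xi\to\Gamma .
\]
\end{definition}

Every area minimizing boundary that is a cone is admissible with either of its sides. Indeed, its singular set has dimension at most $n-7$, and its regular part is connected by \cite{BG}. For $n\ge3$, the cone over any closed embedded minimal hypersurface of $S^n$ is admissible as well. A leaf satisfies $x\cdot\nu\ne0$ everywhere, and its dilates foliate $E$.

\medskip\noindent\textbf{Classical Tools.}
We also use the following results.
\begin{description}
\item[(T1)] \emph{Barriers} \cite{SW}, \cite{Wh}. Suppose that near a point $x\in\spt V$ the support lies in a closed region $D$ with smooth boundary, and $x\in\partial D$. Then the mean curvature vector of $\partial D$ at $x$ does not point strictly into $D$. If $\partial D$ is minimal, then $\spt V$ contains a neighborhood of $x$ in $\partial D$.
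\item[(T2)] \emph{Ilmanen's maximum principle} \cite{I}. If the supports of two stationary varifolds meet in an $\cH^{n-2}$-null set, then they are disjoint.
\item[(T3)] \emph{Least gradient functions} \cite[Theorem 1]{BDG}. If $g\in BV_{loc}(E)$ minimizes total variation under compactly supported changes in $E$, then each set $\{g\ge t\}$ minimizes perimeter under such changes.
\item[(T4)] \emph{Weak Harnack inequality} \cite[Theorem 6]{BG}, in the form used in \cite{S2}. Let $H$ be an area minimizing boundary near $x_0\in H$, and let $\phi\ge0$ be bounded, smooth and superharmonic on its regular part. For small $r$, the infimum of $\phi$ in $H\cap B_r(x_0)$ is at least a positive multiple of its mean value there.
\end{description}

\subsection{Shadows}

Let $V\neq0$ be a stationary varifold with $0\notin K:=\spt V$, and put $\pi(x):=x/|x|$.

\begin{definition}[Shadow and Visible Sheet]
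The \textbf{shadow} of $V$ is $\Sh:=\pi(K)\subset S^n$. The \textbf{first hit function} is
\[
u:S^n\to\R\cup\{+\infty\},\qquad u(\xi):=\inf\{t\mid e^t\xi\in K\}.
\]
For $\xi\in\Sh$ we call $x(\xi):=e^{u(\xi)}\xi$ the \textbf{visible point} over $\xi$.
\end{definition}

Since $K$ is closed and misses $0$, the function $u$ is lower semicontinuous and bounded below. Also $\Sh=\{u<\infty\}$ and $x(\xi)\in K$. Where $V$ has an approximate tangent plane, we write
\[
c(x):=|x\cdot\nu|/|x|
\]
for the cosine of the angle of incidence. The letter $P$ denotes perimeter, in $S^n$ or in $\R^{n+1}$.

\subsection{Main Results}

The first result holds for every stationary varifold that misses the origin.

\medskip\noindent\textbf{Theorem 1 (Shadow Inequality, see Section \ref{flux})}
\emph{Let $V\ne0$ be a stationary varifold with $0\notin\spt V$. Then its shadow has finite perimeter, and}
\[
P(\Sh)\ \le\ n\int_{\Sh}c(x(\xi))\,d\xi\ \le\ n\,\omega_n\,\Theta(V).
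\]

Equality holds, for instance, for affine hyperplanes. Our main theorem comes from the case of equality.

\medskip\noindent\textbf{Theorem 2 (One-Sided Regularity, see Section \ref{reg})}
\emph{Let $(C,E)$ be admissible, and let $V\neq0$ be a stationary varifold with}
\[
\spt V\subset\overline E\qquad\text{\emph{and}}\qquad\Theta(V)<2\,\Theta(C).
\]
\emph{Then either $V=|C|$, or $V=|H|$ for a leaf $H$ in $E$. In the second case:}
\begin{itemize}
\item \emph{$C$ and $H$ minimize area among boundaries of subsets of $E$;}
\item \emph{if $C$ is area minimizing in $\R^{n+1}$, then so is $H$.}
\end{itemize}
\emph{In particular, every area minimizing boundary contained in an open side of an area minimizing cone is a smooth radial graph, and its dilates foliate that side.}

\medskip
The factor $2$ is sharp even for connected hypersurfaces. For $n\ge3$, the catenoid lies on one side of a hyperplane and has density $2$ at infinity.

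For a cylinder, every point of the axis can serve as the light source. This gives the following result.

\medskip\noindent\textbf{Theorem 3 (Liouville Theorem for Cylinders, see Section \ref{cyl})}
\emph{In Theorem 2, suppose that $(C,E)=(C_0\times\R^k,E_0\times\R^k)$. Then $V=|C|$, or $V=|H_0\times\R^k|$ for a leaf $H_0$ in $E_0$. If $C_0$ is area minimizing with an isolated singularity, then $H_0$ is a dilate of its Hardt--Simon leaf.}

\medskip
This removes both strictness assumptions from the theorem of \cite{ES}, and the splitting holds for singular cross-sections too. Next we have the local form of Theorem 2, valid at an arbitrary singular point.

\medskip\noindent\textbf{Theorem 4 (One-Sided Blow-Ups, see Section \ref{blow})}
\emph{Let $M$ be an area minimizing boundary in a smooth Riemannian $(n+1)$-manifold, and let $p\in M$. Let $V_j$ be stationary varifolds in this manifold with $\spt V_j\cap M=\emptyset$ and $V_j\to|M|$. Put $d_j:=\dist(p,\spt V_j)$.}

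\emph{Then the rescalings of $V_j$ by $d_j^{-1}$ around $p$ subconverge smoothly on compact sets, with multiplicity one, to a leaf of a tangent cone of $M$ at $p$. In particular, for each $R$, the varifold $V_j$ is smooth in $B_{Rd_j}(p)$ for all large $j$.}

\medskip
At infinity we obtain a statement about all entire minimal graphs. For tangent cylinders whose cross-section has an isolated singularity, much finer asymptotics are studied in \cite{S3}.

\medskip\noindent\textbf{Theorem 5 (Level Sets of Entire Graphs, see Section \ref{blow})}
\emph{Let $w:\R^n\to\R$ be a non-affine solution of the minimal surface equation. Let $\rho(t)$ be the distance from $(0,t)$ to its graph. Along any sequence $|t|\to\infty$, the sets $\rho(t)^{-1}\{w=t\}$ subconverge smoothly on compact sets to a leaf of an area minimizing cone $C_0\subset\R^n$, where $C_0\times\R$ is a tangent cone of the graph at infinity.}

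\begin{remark}[Criticality]\label{crit}
The argument in \cite{L2} uses the assertion of \cite[Theorem 8]{L1} that positive solutions at the principal eigenvalue are unique up to multiples. Let $C_0\subset\R^8$ be the Simons cone. On $C_0\times\R$, let $r$ be the distance to the axis and $y$ the coordinate along it. The operator $L=-\Delta-\frac{25}4r^{-2}$ is shifted $\mathcal S$-adapted in the sense of \cite{L1}. Its principal eigenvalue is $0$, because $25/4$ is the sharp Hardy constant. For functions $f(r,y)$,
\[
-L(r^{-5/2}f)=r^{-5/2}(f_{rr}+r^{-1}f_r+f_{yy}).
\]
Thus both $r^{-5/2}$ and $r^{-5/2}(r^2+y^2)^{-1/2}$ are positive solutions.\qed
\end{remark}

\section{The Shadow Inequality}

Throughout this chapter, $V\ne0$ is a stationary varifold with $0\notin K=\spt V$. The operators $\nabla$ and $\dv$ are those of $S^n$, and $D$ is the Euclidean derivative.

\subsection{Monotonicity along Rays}

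Let $K^*$ be the set of points of $K$ at which $V$ has an approximate tangent plane and $c>0$.

\begin{lemma}[Counting Sheets]\label{count}
The set $\pi(K\setminus K^*)$ has measure zero, and
\begin{equation}\label{mono}
\omega_n\Theta(V)=\int\frac{(x\cdot\nu)^2}{|x|^{n+2}}\,d\|V\|
=\int_{S^n}\ \sum_{x\in K^*\cap\pi^{-1}(\xi)}\theta(x)\,c(x)\,d\xi .
\end{equation}
\end{lemma}

\begin{proof}
The first equality is the monotonicity formula centered at $0\notin K$. Since $\theta\ge1$ on $K$, the set $K$ is countably rectifiable, and $V$ has an approximate tangent plane at $\cH^n$-almost every point of $K$. The Jacobian of $\pi$ on this plane is $c(x)|x|^{-n}$. The area formula gives the other two assertions.
\end{proof}

\subsection{The Visible Sheet as a Supersolution}

For a function $\varphi$ on an open subset of $S^n$, set
\[
W_\varphi:=\sqrt{1+|\nabla\varphi|^2},\qquad
\cM\varphi:=\dv\frac{\nabla\varphi}{W_\varphi}-\frac n{W_\varphi}.
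\]
The radial graph $\{e^{\varphi(\xi)}\xi\}$ has the unit normal $\nu=(\xi-\nabla\varphi)/W_\varphi$, which points away from the origin. Its mean curvature vector is $e^{-\varphi}(\cM\varphi)\,\nu$. The operator $\cM$ is elliptic, commutes with rotations and is unchanged by adding constants.

Suppose that a smooth $\varphi$ touches $u$ from below at $\xi\in\Sh$. Near $x(\xi)$, the set $K$ then lies in $\{e^t\eta\mid t\ge\varphi(\eta)\}$. Hence (T1) gives
\begin{equation}\label{visc}
\cM\varphi(\xi)\le0 .
\end{equation}

The function $u$ may jump and may be infinite. To integrate \eqref{visc} we use inf-convolution, a standard device for viscosity solutions, cf.\ \cite{CIL}. For $j\ge1$ let
\begin{equation}\label{inf}
u_j(\xi):=\min_{\eta\in S^n}\Big(u(\eta)+\frac j2|\xi-\eta|^2\Big),\qquad W_j:=W_{u_j}.
\end{equation}
Each $u_j$ is an infimum of functions with uniformly bounded first and second derivatives. It is therefore Lipschitz and semiconcave. Since $u$ is lower semicontinuous and bounded below, $u_j\uparrow u$ pointwise on $S^n$.

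\begin{lemma}[Defect Measures]\label{defect}
There is a nonnegative Radon measure $\mu_j$ on $S^n$ such that
\begin{equation}\label{mu}
\int\zeta\,d\mu_j=\int_{S^n}\frac{n\zeta+\nabla u_j\cdot\nabla\zeta}{W_j}\,d\xi
\qquad\text{for all Lipschitz functions }\zeta .
\end{equation}
\end{lemma}

\begin{proof}
Let a smooth $\varphi$ touch $u_j$ from below at $\xi_0$, and let $\eta$ attain the minimum in \eqref{inf} for $\xi_0$. Choose a rotation $Q$ of a $2$-plane with $Q\xi_0=\eta$, extended by the identity on the orthogonal complement, where the plane contains $\xi_0$ and $\eta$. Then $|Q\xi-\xi|\le|\eta-\xi_0|$ for all $\xi\in S^n$. Hence, near $\xi_0$,
\[
\varphi(\xi)\le u_j(\xi)\le u(Q\xi)+\tfrac j2|\eta-\xi_0|^2,
\]
with equality at $\xi_0$. Applying \eqref{visc} at $\eta$ gives $\cM\varphi(\xi_0)\le0$.

By Alexandrov's theorem, $u_j$ has a second order expansion at almost every point. At such a point it is touched from below by a smooth function with the same gradient and with Hessian smaller by $\delta$ times the metric, for any $\delta>0$. Thus $\cM u_j\le0$ pointwise almost everywhere.

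It remains to show that the right side of \eqref{mu} is nonnegative for $\zeta\ge0$. By a partition of unity, we may assume that $\zeta$ is supported in a chart. Let $w_k$ be mollifications of $u_j$ in this chart. Their gradients are uniformly bounded, and their Hessians are uniformly bounded above. Both converge almost everywhere to those of $u_j$. By ellipticity, the functions $\cM w_k$ are uniformly bounded above. Fatou's lemma therefore yields
\[
-\int\frac{n\zeta+\nabla u_j\cdot\nabla\zeta}{W_j}
=\lim_{k\to\infty}\int\zeta\,\cM w_k\le\int\zeta\,\cM u_j\le0 .
\]
The Riesz representation theorem provides $\mu_j$.
\end{proof}

Next we show that the regularization recovers the slope of the visible sheet. This needs only the existence of tangent planes.

\begin{lemma}[Convergence of Slopes]\label{slope}
For almost every $\xi\in\Sh$, the gradients $\nabla u_j(\xi)$ converge, and $1/W_j(\xi)\to c(x(\xi))$.
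\end{lemma}

\begin{proof}
By Lemma \ref{count} and Rademacher's theorem, we may assume that $x(\xi)\in K^*$ and that all $u_j$ are differentiable at $\xi$. Near $x(\xi)$ we use the coordinates
\[
(v,t)\mapsto e^{u(\xi)+t}\exp_\xi v,\qquad (v,t)\in T_\xi S^n\times\R .
\]
The tangent plane is transverse to the ray, so it has the form $\{t=q\cdot v\}$. Then $c(x(\xi))=(1+|q|^2)^{-1/2}$. The blow-ups of $K$ at $x(\xi)$ converge to this plane locally in Hausdorff distance. Therefore:
\begin{enumerate}
\item[(a)] points $(v,t)$ of $K$ that tend to $0$ satisfy $t=q\cdot v+o(|v|)$;
\item[(b)] there are points $(v_j',t_j')$ of $K$ with $j(v_j',t_j')\to(-q,-|q|^2)$.
\end{enumerate}
Using $\exp_\xi v_j'$ as a competitor in \eqref{inf}, we get from (b)
\begin{equation}\label{upper}
\limsup_{j\to\infty}\ j\,\big(u_j(\xi)-u(\xi)\big)\le-\tfrac12|q|^2 .
\end{equation}

Let $\eta_j$ attain the minimum in \eqref{inf}. Then
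\[
u(\eta_j)+\tfrac j2|\xi-\eta_j|^2\le u(\xi).
\]
As $u$ is bounded below and lower semicontinuous, $\eta_j\to\xi$ and $u(\eta_j)\to u(\xi)$. Write $\eta_j=\exp_\xi v_j$ with $v_j\to0$. By (a),
\[
0\ge u_j(\xi)-u(\xi)=q\cdot v_j+o(|v_j|)+\tfrac j2|v_j|^2(1+o(1)).
\]
So $jv_j$ is bounded. By \eqref{upper}, each limit point $z$ of $jv_j$ satisfies $q\cdot z+\frac12|z|^2\le-\frac12|q|^2$, which means $z=-q$.

Finally, $u(\eta_j)+\frac j2|\cdot-\eta_j|^2$ touches $u_j$ from above at $\xi$. Hence $\nabla u_j(\xi)=-jv_j(1+o(1))\to q$.
\end{proof}

\subsection{The Flux Estimate}\label{flux}

We prove Theorem 1 with an additional term, which will be used in the case of equality.

\begin{proposition}[Shadow Inequality with Defect]\label{shadow}
For every $T_0\in\R$,
\begin{equation}\label{main}
P(\Sh)+\limsup_{j\to\infty}\mu_j(\{u_j\le T_0\})
\ \le\ n\int_{\Sh}c(x(\xi))\,d\xi\ \le\ n\,\omega_n\Theta(V).
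\end{equation}
\end{proposition}

\begin{proof}
For the second inequality, keep only the visible point in the sum in \eqref{mono}.

For the first, fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty]$. For $T\ge T_0$ put $\chi_T(t):=\chi(t-T)$. Insert $\zeta=\chi_T(u_j)$ in \eqref{mu}, and note that
\[
\frac{|\nabla u_j|^2}{W_j}=W_j-\frac1{W_j}\ge|\nabla u_j|-\frac1{W_j}.
\]
This gives
\[
\int_{S^n}|\nabla(\chi_T(u_j))|\,d\xi+\mu_j(\{u_j\le T_0\})
\le\int_{S^n}\frac{n\chi_T(u_j)+|\chi_T'(u_j)|}{W_j}\,d\xi .
\]
Let $j\to\infty$. On the left, total variation is lower semicontinuous. On the right, the integrands are bounded and tend to zero off $\Sh$, and Lemma \ref{slope} gives their limit on $\Sh$. Thus
\[
\int_{S^n}|\nabla(\chi_T(u))|+\limsup_{j\to\infty}\mu_j(\{u_j\le T_0\})
\le\int_{\Sh}\big(n\chi_T(u)+|\chi_T'(u)|\big)\,c(x(\xi))\,d\xi ,
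\]
where the first term denotes the total variation. As $T\to\infty$, we have $\chi_T(u)\to1_{\Sh}$ and $\chi_T'(u)\to0$, pointwise and boundedly. Lower semicontinuity and dominated convergence give \eqref{main}.
\end{proof}

\section{Regularity on One Side of a Cone}\label{reg}

In this chapter $(C,E)$ is admissible, and we prove Theorem 2.

\subsection{Tangent Cones at Infinity}

The following consequence of the maximum principles is standard; compare \cite[Section 2]{ES}.

\begin{lemma}[One-Sided Varifolds]\label{dich}
Let $V\neq0$ be a stationary varifold with $\spt V\subset\overline E$.
\begin{enumerate}
\item[(i)] Either $\spt V\subset E$ or $C\subset\spt V$.
\item[(ii)] If $\Theta(V)<\infty$, there is an integer $m\ge1$ such that $\Theta(V)=m\Theta(C)$ and the dilates $\lambda V$ converge to $m|C|$ as $\lambda\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (T1), the set $\spt V\cap(C\setminus\sigma)$ is open and closed in $C\setminus\sigma$. If it is nonempty, then $C\subset\spt V$. Otherwise $\spt V\cap C\subset\sigma$, and (T2) shows that this intersection is empty. This proves (i).

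Let $V_\infty$ be a tangent cone of $V$ at infinity. Its support lies in $\overline E$ and contains $0\in C$. By (i), $V_\infty-|C|$ is again a stationary cone in $\overline E$. If it is nonzero, we repeat the subtraction. Since the density is finite, we end with $V_\infty=m|C|$. The integer $m=\Theta(V)/\Theta(C)$ does not depend on the choice of $V_\infty$.
\end{proof}

Now let $V$ be as in Theorem 2. Then $m=1$, so
\begin{equation}\label{down}
\Theta(V)=\Theta(C)\qquad\text{and}\qquad\lambda V\to|C|\ \text{ as }\lambda\to0 .
\end{equation}
If $C\subset\spt V$, then $\Theta(V-|C|)=0$, and hence $V=|C|$. From now on we assume the other alternative, $K=\spt V\subset E$. In particular $0\notin K$, and Chapter 2 applies.

\subsection{Equality in the Shadow Inequality}

\begin{proposition}[Vanishing Defect]\label{equal}
We have $\Sh=\Omega$, and $u$ is locally bounded on $\Omega$. Moreover, $\mu_j(\Omega')\to0$ for every compact $\Omega'\subset\Omega$.
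\end{proposition}

\begin{proof}
Clearly $\Sh\subset\Omega$. We first show that these two sets agree near each $\xi_0\in\Gamma\setminus\sigma$.

Take Fermi coordinates $(\xi,s)\in U\times(-s_0,s_0)$ on $S^n$, where $U\Subset\Gamma\setminus\sigma$ is a small neighborhood of $\xi_0$ and $\Omega$ corresponds to $s>0$. By \eqref{down} and Allard's theorem, $\lambda K$ converges smoothly to $C$ away from $\sigma$. So there is an $R$ such that, in the cone over this chart, $K\cap\{|x|\ge R\}$ is a smooth graph
\[
s=f(r,\xi),\qquad r=|x|\ge R,\quad\xi\in U,
\]
with $f(r,\xi)\to0$ as $r\to\infty$. Since $K\subset E$, we have $f>0$. By the intermediate value theorem, $\Sh$ contains $\{(\xi,s)\mid0<s<f(R,\xi)\}$. Thus $\Sh$ and $\Omega$ agree near $\xi_0$.

It follows that
\[
P(\Sh)\ \ge\ \cH^{n-1}(\Gamma\setminus\sigma)+P(\Sh;\Omega)\ =\ n\,\omega_n\Theta(C)+P(\Sh;\Omega).
\]
Comparing this with \eqref{main} and \eqref{down}, we find
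\begin{equation}\label{zero}
P(\Sh;\Omega)=0,\qquad\text{and}\qquad\mu_j(\{u_j\le T_0\})\to0\ \text{ for every }T_0 .
\end{equation}
The set $\Omega$ is connected and $\Sh$ has positive measure. Hence $\Sh$ has full measure in $\Omega$.

Let $\Omega'\subset\Omega$ be compact. Since $\lambda K\to C$ locally in Hausdorff distance, $K\cap\pi^{-1}(\Omega')$ is bounded, and therefore compact. So $\Sh\cap\Omega'$ is compact, and $u\le T_0$ on it for some $T_0$. Thus $\Sh$ is closed in $\Omega$. Being dense, it equals $\Omega$. Finally $u_j\le u\le T_0$ on $\Omega'$, and \eqref{zero} gives $\mu_j(\Omega')\to0$.
\end{proof}

\subsection{Calibration and Smoothness}

Consider the region behind the visible sheet,
\[
F:=\{e^t\xi\mid\xi\in S^n,\ u(\xi)\le t<\infty\}\subset E .
\]
It is closed in $\R^{n+1}$, because $u$ is lower semicontinuous and bounded below on $S^n$.

\begin{lemma}[Calibration]\label{calib}
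The set $F$ minimizes perimeter under compactly supported changes in $E$.
\end{lemma}

\begin{proof}
For $x=r\xi\in E$ set
\[
g_j(x):=\log r-u_j(\xi),\qquad g(x):=\log r-u(\xi),\qquad
Z_j(x):=\frac{\xi-\nabla u_j(\xi)}{W_j(\xi)}=\frac{Dg_j}{|Dg_j|}.
\]
By Proposition \ref{equal}, $g_j\to g$ pointwise and locally boundedly. By Lemma \ref{slope}, the $Z_j$ converge almost everywhere to a unit vector field $Z$.

Let $\psi$ be Lipschitz with compact support in $E$. Integration by parts in $r$ and \eqref{mu} give
\begin{equation}\label{div}
-\int Z_j\cdot D\psi\,dx=\int_0^\infty r^{n-1}\int_{S^n}\psi(r\xi)\,d\mu_j(\xi)\,dr .
\end{equation}
By Proposition \ref{equal}, the right side tends to zero, uniformly for $\psi$ with a common bound and a common compact support. In particular, $Z$ is divergence free in $E$ in the sense of distributions.

Let $0\le\zeta\in C_c^\infty(E)$. Taking $\psi=\zeta g_j$ in \eqref{div} shows that
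\[
\int\zeta\,|Dg_j|\,dx\ \longrightarrow\ -\int g\,Z\cdot D\zeta\,dx .
\]
Hence $g\in BV_{loc}(E)$, and
\begin{equation}\label{cal1}
\int\zeta\,d|Dg|\le-\int g\,Z\cdot D\zeta\,dx .
\end{equation}
The mollifications of $Z$ are divergence free and have length at most one. Integrating by parts with them and passing to the limit, we get
\begin{equation}\label{cal2}
-\int h\,Z\cdot D\zeta\,dx\le\int\zeta\,d|Dh|\qquad\text{for all }h\in BV_{loc}(E).
\end{equation}
Suppose that $h-g$ has compact support in $E$, and choose $\zeta=1$ near this support. Then \eqref{cal1} and \eqref{cal2} give $\int\zeta\,d|Dg|\le\int\zeta\,d|Dh|$. So $g$ has least gradient, and (T3) applies to $F=\{g\ge0\}$.
\end{proof}

Let $H$ be the support of the perimeter measure of $F$. It is closed in $\R^{n+1}$ and contained in $E$, so $|H|$ is stationary in all of $\R^{n+1}$. The next step is the known fact that star-shaped minimizers are smooth, cf.\ \cite{HS} and \cite{W}. We include the argument.

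\begin{lemma}[Smoothness]\label{smooth}
$H$ is a leaf, and its graph function $v$ equals $u$ almost everywhere.
\end{lemma}

\begin{proof}
Let $\nu$ be the inner normal of $F$. Since $1_F$ is nondecreasing along rays, $\phi:=x\cdot\nu\ge0$ on the regular part of $H$. This is the Jacobi field of dilations, so
\[
\Delta_H\phi=-|A|^2\phi\le0 .
\]
By (T4), each point of $H$ has a neighborhood in which either $\phi\equiv0$ or $\phi$ has a positive lower bound. The points of the first kind form an open and closed subset $H'\subset H$. Then $|H'|$ is stationary and misses $0$, and \eqref{mono} gives $\Theta(H')=0$. So $H'$ is empty.

Consequently, near any $x_0\in H$, the function $\nu\cdot x_0$ has a positive lower bound. Thus $H$ is a Lipschitz graph near $x_0$, see \cite[Theorem 4.8]{G}. Lipschitz solutions of the minimal surface equation are smooth. Hence $H$ is smooth, and up to a null set $F$ is a smooth domain with boundary $H$.

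At every intersection with $H$, a ray enters this domain transversally. So each ray meets $H$ at most once. Each ray through $\Omega$ does meet $H$, because $u$ is locally bounded. Therefore $H$ is the radial graph of some $v\in C^\infty(\Omega)$, and $v=u$ almost everywhere. Since $H$ is closed and disjoint from $C$, we have $v\to\infty$ at $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem 2]
By Lemma \ref{smooth}, a dense subset of $H$ consists of visible points. Hence $H\subset K$, and $V-|H|$ is a stationary varifold. Lemma \ref{dich}(ii) gives $\Theta(H)\ge\Theta(C)=\Theta(V)$. Thus $\Theta(V-|H|)=0$, and $V=|H|$.

We turn to minimality. All perimeters are now taken in a ball $B=B_R$. For $0<\lambda<1$, the closed sets $F_\lambda:=\lambda F\subset E$ contain $F$, and they exhaust $E$ as $\lambda\to0$. By \eqref{down}, $P(F_\lambda)\to P(E)$. For any $G\subset E$,
\[
P(G\cap F_\lambda)\le P(G)+P(F_\lambda)-P(G\cup F_\lambda).
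\]
Since $G\cup F_\lambda\to E$ in $L^1(B)$, lower semicontinuity gives
\begin{equation}\label{cut}
\limsup_{\lambda\to0}P(G\cap F_\lambda)\le P(G).
\end{equation}

If $G\subset E$ and $G\triangle F\Subset B$, then $G\cap F_\lambda$ differs from $F$ within a compact subset of $E\cap B$. Lemma \ref{calib} and \eqref{cut} give $P(F)\le P(G)$.

If $G\subset E$ and $G\triangle E\Subset B$, the dilated form of Lemma \ref{calib} gives $P(F_\lambda)\le P(G\cap F_\lambda)$. Hence $P(E)\le P(G)$.

Now let $C$ be area minimizing, and let $G\subset\R^{n+1}$ be any set with $G\triangle F\Subset B$. Then $P(E)\le P(G\cup E)$, so
\[
P(F)\le P(G\cap E)\le P(G)+P(E)-P(G\cup E)\le P(G).
\]

Finally, an area minimizing boundary has finite density at infinity. Its tangent cones at infinity are minimizing boundaries, and so have multiplicity one. If it lies in $E$, then $m=1$ in Lemma \ref{dich}(ii), and the density hypothesis holds automatically.
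\end{proof}

\section{Liouville Theorems and Asymptotic Analysis}

\subsection{Cylindrical Cones}\label{cyl}

\begin{proof}[Proof of Theorem 3]
Suppose that $V=|H|$ for a leaf $H$, and let $y\in\{0\}\times\R^k$. The translate $H-y$ lies in $E$ and has the same density at infinity. By Theorem 2 it is a leaf as well. Hence
\[
(x-y)\cdot\nu(x)\ne0\qquad\text{for all }x\in H\text{ and all }y\in\{0\}\times\R^k .
\]
An affine function of $y$ without zeros is constant. So $\{0\}\times\R^k$ is everywhere tangent to the closed hypersurface $H$, and $H=H_0\times\R^k$. The slice $H_0$ is minimal and is a radial graph over the link of $E_0$. Thus it is a leaf.

If $C_0$ is area minimizing, then so are $C$, $H$ and $H_0$. If in addition its singularity is isolated, \cite[Theorem 2.1]{HS} says that the minimizing boundaries in $E_0$ are the dilates of a single leaf.
\end{proof}

\subsection{Blow-Ups and Blow-Downs}\label{blow}

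\begin{proof}[Proof of Theorem 4]
We have $0<d_j\to0$. Rescale by $d_j^{-1}$ in normal coordinates at $p$. Along a subsequence, $M$ converges to an area minimizing tangent cone $C$, and its two sides converge to the sides $E^\pm$ of $C$. The density of $M$ at $p$ is $\Theta(C)$.

Fix $R$ and a small $r>0$. By the Riemannian monotonicity formula, for large $j$,
\[
\frac{\|V_j\|(B_{Rd_j}(p))}{\omega_n(Rd_j)^n}\le(1+O(r))\,\frac{\|V_j\|(B_r(p))}{\omega_nr^n}.
\]
Let first $j\to\infty$ and then $r\to0$. We see that the rescaled $V_j$ subconverge to a stationary varifold $V$ with $\Theta(V)\le\Theta(C)$. Its support has distance $1$ from the origin.

Since $\spt V_j$ misses $M$, the restrictions of $V_j$ to the two sides of $M$ are stationary. Thus $V=V^++V^-$, with $V^\pm$ stationary and supported in $\overline{E^\pm}$. By Theorem 2 and \eqref{down}, each nonzero summand is a leaf of density $\Theta(C)$ at infinity. So exactly one summand is nonzero, and $V$ is a leaf with multiplicity one. By Allard's theorem, the convergence is smooth. The argument applies to every subsequence, which gives the last assertion.
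\end{proof}

\begin{proof}[Proof of Theorem 5]
Let $M$ be the graph of $w$, which is an area minimizing boundary. As $w$ is locally bounded, $\rho(t)\to\infty$ when $|t|\to\infty$. By De Giorgi's theorem \cite[Chapter 17]{G}, every tangent cone of $M$ at infinity is a vertical cylinder, since $w$ is not affine. So along a subsequence $t$ has a fixed sign and
\[
\rho(t)^{-1}M\to C_0\times\R .
\]
The minimizing boundaries $M_t:=\rho(t)^{-1}(M-(0,t))$ lie on one side of $\rho(t)^{-1}M$ and have distance $1$ from the origin. They subconverge to a minimizing boundary in a closed side of $C_0\times\R$, again at distance $1$ from the origin.

By Theorems 2 and 3, the limit is $H_0\times\R$ for a leaf $H_0$ of $C_0$. By Allard's theorem, the convergence is smooth. The limit is transverse to $\{x_{n+1}=0\}$, and the slice of $M_t$ by this hyperplane is $\rho(t)^{-1}\{w=t\}$. These slices therefore converge smoothly to $H_0$.
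\end{proof}

{\footnotesize
\begin{thebibliography}{BDG}

\bibitem[BDG]{BDG} E. Bombieri, E. De Giorgi and E. Giusti, Minimal cones and the Bernstein problem, Invent. Math. 7 (1969), 243--268.

\bibitem[BG]{BG} E. Bombieri and E. Giusti, Harnack's inequality for elliptic differential equations on minimal surfaces, Invent. Math. 15 (1972), 24--46.

\bibitem[CIL]{CIL} M. Crandall, H. Ishii and P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, Bull. Amer. Math. Soc. 27 (1992), 1--67.

\bibitem[CMS]{CMS} O. Chodosh, C. Mantoulidis and F. Schulze, Generic regularity for minimizing hypersurfaces in dimensions 9 and 10, arXiv:2302.02253.

\bibitem[ES]{ES} N. Edelen and G. Sz\'ekelyhidi, A Liouville-type theorem for cylindrical cones, arXiv:2301.05967.

\bibitem[G]{G} E. Giusti, Minimal Surfaces and Functions of Bounded Variation, Birkh\"auser, 1984.

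\bibitem[HS]{HS} R. Hardt and L. Simon, Area minimizing hypersurfaces with isolated singularities, J. Reine Angew. Math. 362 (1985), 102--129.

\bibitem[I]{I} T. Ilmanen, A strong maximum principle for singular minimal hypersurfaces, Calc. Var. Partial Differential Equations 4 (1996), 443--467.

\bibitem[L1]{L1} J. Lohkamp, Potential Theory on Minimal Hypersurfaces I: Singularities as Martin Boundaries, arXiv preprint, October 2018.

\bibitem[L2]{L2} J. Lohkamp, Minimal Smoothings of Area Minimizing Cones, arXiv:1810.03157.

\bibitem[Li]{Li} Z. Liu, Stationary one-sided area-minimizing hypersurfaces with isolated singularities, arXiv:1904.02289.

\bibitem[S1]{S1} L. Simon, Lectures on Geometric Measure Theory, Proc. Centre Math. Anal. 3, Australian National University, 1983.

\bibitem[S2]{S2} L. Simon, A strict maximum principle for area minimizing hypersurfaces, J. Differential Geom. 26 (1987), 327--335.

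\bibitem[S3]{S3} L. Simon, Entire solutions of the minimal surface equation, J. Differential Geom. 30 (1989), 643--688.

\bibitem[S4]{S4} L. Simon, A Liouville-type theorem for stable minimal hypersurfaces, Ars Inven. Anal. (2021), Paper No. 5.

\bibitem[SW]{SW} B. Solomon and B. White, A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals, Indiana Univ. Math. J. 38 (1989), 683--691.

\bibitem[W]{W} Z. Wang, Mean convex smoothing of mean convex cones, Geom. Funct. Anal. 34 (2024), 263--301.

\bibitem[Wh]{Wh} B. White, The maximum principle for minimal varieties of arbitrary codimension, Comm. Anal. Geom. 18 (2010), 421--432.

\end{thebibliography}}

\end{document}
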